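\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{remarka}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Av}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\av}{\operatorname{av}}

\begin{document}

\title[Endpoint maximal estimates over fractal sets of times]{Endpoint maximal estimates for waves and spherical means over fractal sets of times: an arithmetic dichotomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Maximal operators for the half-wave propagator and for spherical means, with times restricted to a set $E\subset[1,2]$, are studied at the critical $L^p$-Sobolev regularity. The endpoint estimate is proved for all $d\ge2$ and all $1<p<2$ when $E$ is the sum of an arbitrary set and a Cantor set that satisfies an arithmetic condition. For equally spaced Cantor sets that tile, it fails in every dimension once $p>\frac{2d}{d+1}$. In this range the estimate holds for the central Cantor set of ratio $1/b$ exactly when the integer $b$ is odd.
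\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$, let $\sigma_t$ be the normalized surface measure on the sphere of radius $t$ about the origin in $\R^d$, and put $A_tf=f*\sigma_t$. With a set $E\subset[1,2]$ we associate the maximal operators
\[ M_Ef=\sup_{t\in E}|A_tf|,\qquad W_Ef=\sup_{t\in E}|e^{it\sqrt{-\Delta}}f|, \]
defined at first for Schwartz functions. Write $N(E,\delta)$ for the covering number of $E$ by intervals of length $\delta$, and suppose that $N(E,\delta)\lesssim\delta^{-\beta}$ with $0<\beta<1$. For $1<p\le2$ let
\[ s_\beta(p)=\tfrac\beta p-\tfrac{d-1}{p'}. \]
We are concerned with the Sobolev estimates
\begin{equation}\label{eq:main}
\|M_Ef\|_p\lesssim\|f\|_{L^p_s},\qquad \|W_Ef\|_p\lesssim\|f\|_{L^p_{s+(d-1)/2}}.
\end{equation}
They hold for $s>s_\beta(p)$, by the frequency localized bounds that underlie the work of Seeger, Wainger and Wright \cite{SWW95}. If $E$ has upper Minkowski dimension $\beta$, small bump functions show that they fail for $s<s_\beta(p)$. Our subject is the endpoint $s=s_\beta(p)$.

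Most of the earlier work deals with $p_\beta=1+\frac\beta{d-1}$, where $s_\beta(p)=0$. It was conjectured in \cite{SWW97} that the covering bound suffices for the endpoint estimate at $p_\beta$; see \cite[Problem 3.2]{RS}. This is true on radial functions \cite{SWW97}, and Beltran, Roos and Seeger \cite{BRS} have extended the radial theory to $L^p\to L^q$ bounds. For general functions an argument of Bourgain \cite{Bo} gives restricted weak type. Seeger, Tao and Wright \cite{STW} proved the conjecture under a regularity hypothesis, which admits convex sequences but excludes the middle third Cantor set. They asked about that set, as do Roos and Seeger in \cite[Problem 3.3]{RS}. Off-diagonal endpoint results can be found in \cite{AHRS} and, for $E=[1,2]$, in \cite{CLL,LZ}.

We show that at the endpoint \eqref{eq:main} depends on the arithmetic of $E$, in every dimension. We prove it in the whole range $1<p<2$ for a large class of sets, and we disprove it for some of the simplest self-similar sets.

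\subsubsection*{Sets with a Cantor summand}
For an integer $b\ge3$ and a set $D\subset\{0,\dots,b-1\}$ with $n\ge2$ elements, put
\[ C_{b,D}=\Big\{\sum_{i\ge1}a_ib^{-i}:a_i\in D\Big\},\qquad \Phi(z)=\sum_{a\in D}z^a. \]
We call $(b,D)$ \emph{admissible} if every zero of $\Phi$ on the unit circle is a root of unity whose order is prime to $b$. Examples are $D=\{0,\dots,n-1\}$ with $\gcd(n,b)=1$, and every $D$ for which $\Phi$ has no zero on the circle, such as $\{0,1,3\}$.

\begin{thm}\label{thm:local}
Let $(b,D)$ be admissible and $c>0$. Let $E'\subset\R$ be any bounded set with $N(E',\delta)\lesssim\delta^{-\beta'}$ for $0<\delta\le1$. Suppose that
\[ E\subset[1,2]\cap(E'+cC_{b,D}),\qquad \beta=\beta'+\tfrac{\log n}{\log b}<1. \]
Then both estimates \eqref{eq:main} hold with $s=s_\beta(p)$, for all $d\ge2$ and all $1<p<2$.
\end{thm}

No regularity is required of $E'$, and the Cantor summand can have arbitrarily small dimension and diameter. At $p=p_\beta$ there is also a version for unbounded sets of radii.

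\begin{thm}\label{thm:global}
Let $d\ge2$, let $E$ and $\beta$ be as in Theorem \ref{thm:local}, and let $\mathcal E=\bigcup_{\mu\in\mathbb Z}2^\mu E$. Then $f\mapsto\sup_{t\in\mathcal E}|A_tf|$ is of weak type $(p_\beta,p_\beta)$.
\end{thm}

The middle third set is $1+2C_{3,\{0,1\}}$. Hence both parts of \cite[Problem 3.3]{RS} have a positive answer.

\subsubsection*{Sets that tile}
For integers $2\le n<b$ let
\[ E_{b,n}=1+\tfrac{b-1}{n-1}\,C_{b,\{0,\dots,n-1\}}. \]
This is the Cantor set in $[1,2]$ obtained by repeatedly keeping $n$ equally spaced subintervals of relative length $1/b$. It satisfies $N(E_{b,n},\delta)\sim\delta^{-\beta}$ with $\beta=\frac{\log n}{\log b}$.

\begin{thm}\label{thm:fail}
Let $d\ge2$ and $\frac{2d}{d+1}<p\le2$, and suppose that $n$ divides $b$. Then for $E=E_{b,n}$ both estimates \eqref{eq:main} fail at $s=s_\beta(p)$, even with $L^{p,\infty}$ on the left.
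\end{thm}

\begin{cor}\label{cor:dich}
Let $n$ be squarefree, $2\le n<b$, $E=E_{b,n}$ and $\beta=\frac{\log n}{\log b}$.
\begin{enumerate}[(i)]
\item For $d\ge2$ and $\frac{2d}{d+1}<p<2$, each of the estimates \eqref{eq:main} holds at $s=s_\beta(p)$ if and only if $n\nmid b$.
\item If $d=2$ and $b<n^3$, then $M_E$ is bounded on $L^{p_\beta}$ if and only if $n\nmid b$.
\end{enumerate}
\end{cor}

\begin{remarka}
Part (ii) shows that the conjecture of \cite{SWW97} is false in the plane. For $d\ge3$ one has $p_\beta<\frac{2d}{d+1}$, so Theorem \ref{thm:fail} does not contradict it. We prove no positive result for sets without an admissible summand. In particular we do not decide whether the endpoint estimate holds for all $E$ when $p<\frac{2d}{d+1}$. The case $p=2$ of Theorem \ref{thm:local} is also left open.
\end{remarka}

\subsubsection*{The method}
The elementary $L^2$ argument bounds, at each scale, the number of cubes on which the linearized adjoint operator is large. We show that the sum over \emph{all} scales obeys almost the same bound (Proposition \ref{prop:count}). Where the adjoint is large, the digits of the selected radius $t(x)$ take few values as $x$ varies over a small ball. By the moment inequality of Welch \cite{We}, some bounded number of these digits must then be correlated. On the other hand, an entropy count shows that at most scales the digits can be changed freely along rays. Admissibility converts the correlation into an oscillation of one fixed function, and by orthogonality that function cannot oscillate at many scales.

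The entropy count is in the spirit of Tao's decrement argument \cite{Tao}. Positivity and the zeros of digit polynomials play a related role in the Favard length estimates of \cite{NPV,BLV}. The summation in \S\ref{sec:sum} uses the sharp function as in \cite{PRS}. A counterexample for a different but related maximal operator was given in \cite[\S8.2]{STW}.

\subsubsection*{Notation}
We put $\delta_j=b^{-j}$ and write $\av_R$ for the average over $R$. Implicit constants may depend on $d,p,b,D,c$, on the covering bound for $E'$, and on the auxiliary integers $L$ and $r$ below. They never depend on scales or on the linearizing function. We fix a dyadic Littlewood--Paley decomposition $I=\sum_{\ell\in2^{\mathbb Z}}P_\ell$, where $P_\ell$ localizes to $\frac12\le\ell|\xi|\le2$.

\subsubsection*{Structure of the paper}
\begin{itemize}
\item \S\ref{sec:digit} contains a division lemma for $\Phi$ and the deduction of Corollary \ref{cor:dich}.
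\item \S\ref{sec:nec} gives the counterexample behind Theorem \ref{thm:fail}.
\item In \S\ref{sec:count} we count the cubes on which the adjoint operator is large.
\item In \S\ref{sec:sum} the scales are summed and the three theorems are proved.
\end{itemize}

\section{Properties of digit polynomials}\label{sec:digit}

For a function $U$ on the unit circle let $\|U\|_A=\sum_\nu|\widehat U(\nu)|$. Recall that $\|U\|_A\lesssim\|U\|_{C^1}$. For $\chi:D\to\mathbb C$ put $\widetilde\chi(z)=\sum_{a\in D}\chi(a)z^a$. The only use of admissibility is the following lemma.

\begin{lemma}\label{lem:div}
Let $(b,D)$ be admissible and let $L\ge1$ be an integer. Then there is $h\ge1$ such that $\Psi(z)=\prod_{k=1}^h\Phi(z^{b^k})$ has the following property. For $0<\theta\le1$ and $|\chi|\le1$ there is a smooth function $U$ on the circle with
\[ U(1)=\tfrac1n\widetilde\chi(1),\qquad \sum_\nu(1+|\nu|)|\widehat U(\nu)|\lesssim\theta^{-3},\qquad \|\widetilde\chi\Psi-U\Phi\Psi\|_A\lesssim\theta^L. \]
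\end{lemma}

\begin{proof}
If $z$ is a zero of $\Phi$ on the circle, then $z^{b^k}=z$ for infinitely many $k$. So for large $h$ the polynomial $\Psi$ vanishes at all these zeros to as high an order as we please. We fix $h$ so that $|\Psi|+|\Psi'|\lesssim|\Phi|^{L+1}$ on the circle.

Let $\eta\in C_c^\infty(\mathbb C)$ be supported in the unit disc and equal to $1$ near $0$, and set
\[ U=(1-\eta(\Phi/\theta))\,\widetilde\chi/\Phi. \]
The function $(1-\eta(\zeta))/\zeta$ is bounded together with its derivatives, so $\|U\|_{C^2}\lesssim\theta^{-3}$. Since $\Phi(1)=n>\theta$, the value $U(1)$ is as claimed. Finally $\widetilde\chi\Psi-U\Phi\Psi=\eta(\Phi/\theta)\widetilde\chi\Psi$ is supported where $|\Phi|\le\theta$, so its $C^1$ norm is $O(\theta^L)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dich}, given Theorems \ref{thm:local} and \ref{thm:fail}]
If $n\mid b$, apply Theorem \ref{thm:fail}. Otherwise some prime $k$ divides $n$ but not $b$. The pair $(b,\{0,\dots,k-1\})$ is admissible. With $c=\frac{b-1}{n-1}$ we have
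\[ E_{b,n}=E'+cC_{b,\{0,\dots,k-1\}},\qquad E'=1+ck\,C_{b,\{0,\dots,n/k-1\}}, \]
and $N(E',\delta)\lesssim\delta^{-\log(n/k)/\log b}$. Thus Theorem \ref{thm:local} applies, and (i) follows. For $d=2$ the condition $b<n^3$ means $p_\beta>\frac43$, which gives (ii).
\end{proof}

\section{Necessary conditions}\label{sec:nec}

\begin{proposition}\label{prop:nec}
Let $n\mid b$, $E=E_{b,n}$, $1<p\le2$ and $s=s_\beta(p)$. If $M_E$ is bounded from $L^p_s$ to $L^{p,\infty}$, then $p\le\frac{2d}{d+1}$.
\end{proposition}

\begin{proof}
Let $D=\{0,\dots,n-1\}$ and $D'=\{0,n,\dots,b-n\}$, so that $D+D'=\{0,\dots,b-1\}$. By self-similarity $E$ contains $1+cC_{b,D}$ for some $0<c\le\frac1{10}$. Put $C'=cC_{b,D'}$ and
\[ E_j=\Big\{1+c\sum_{i\le j}a_i\delta_i:a_i\in D\Big\}\subset E,\qquad C'_j=\Big\{c\sum_{i\le j}a_i\delta_i:a_i\in D'\Big\}\subset C'. \]
The set $C_j'$ has $\delta_j^{\beta-1}$ points, which are $2c\delta_j$-separated, and $C'\subset C_j'+[0,c\delta_j]$.

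Choose $\eta\in C_c^\infty((-\frac12,\frac32))$ equal to $1$ on $[-\frac14,\frac54]$, with vanishing moments of order less than $d$. The terms of
\[ h_j(u)=\sum_{y\in C_j'}\eta\Big(\frac{u-y}{c\delta_j}\Big) \]
have disjoint supports, and $h_j=1$ within distance $c\delta_j/4$ of $C'$. Let $\zeta\ge0$ be a nonzero bump function on $\R^{d-1}$ supported in $|z'|\le\varepsilon$, where $\varepsilon$ is a small constant. For large $J$ set $\theta=\varepsilon J^{-1/2}$ and
\[ f=\sum_{j=J}^{2J}f_j,\qquad f_j(z)=(\theta/\delta_j)^{d-1}h_j(z_1)\,\zeta(\theta z'/\delta_j). \]

We have $\|f_j\|_p\lesssim\theta^{(d-1)/p'}\delta_j^s$. The same bound holds for $\delta_j^d\nabla^df_j$. It also holds for the compactly supported function $\widetilde f_j$ with $f_j=\delta_j^d\partial_1^d\widetilde f_j$. Hence
\[ \|P_\ell f_j\|_p\lesssim\min(\ell/\delta_j,\delta_j/\ell)^d\,\theta^{(d-1)/p'}\delta_j^s. \]
Since $|s|<d$ and $B^s_{p,p}\subset L^p_s$ for $p\le2$, this gives
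\begin{equation}\label{eq:fnorm}
\|f\|_{L^p_s}^p\lesssim J\theta^{(d-1)(p-1)}.
\end{equation}

Fix $x'\in\R^{d-1}$ with $|x'|\le\theta$. The function $\gamma(t)=(t^2-|x'|^2)^{1/2}$ satisfies $\gamma'=1+O(\theta^2)$ on $[1,2]$. Let $\Lambda_j$ be the union of the $b^j$ intervals
\[ y+\gamma(t)+[0,c\delta_j],\qquad y\in C_j',\ t\in E_j. \]
Appending one digit to $y$ and one to $t$ produces $b$ intervals of the next generation. Their left endpoints are $y+\gamma(t)+kc\delta_{j+1}+O(\theta^2\delta_j)$, for $k=0,\dots,b-1$. Therefore $|\Lambda_j\setminus\Lambda_{j+1}|\lesssim\theta^2$. As $|\Lambda_0|=c$, we get $|\Lambda_{2J+2}|\ge c/2$ if $\varepsilon$ is small.

Let $x=(x_1,x')$ with $x_1\in\Lambda_{2J+2}$. Then there is $t\in E$ such that $y_*=x_1-\gamma(t)$ lies within $c\delta_{2J}/16$ of $C'$. The sphere of radius $t$ about $x$ meets the support of $f_j$ only along the graph $z_1=x_1-(t^2-|x'-z'|^2)^{1/2}$. For $|z'|\le\varepsilon\delta_j/\theta$ we have on this graph
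\[ |z_1-y_*|\lesssim\theta|z'|+|z'|^2\lesssim\varepsilon\delta_j, \]
because $\delta_j\le\theta^2$. So $h_j(z_1)=1$ there, and $A_tf_j(x)\gtrsim1$ for all $j\in[J,2J]$, with the same $t$.

Thus $M_Ef\gtrsim J$ on a set of measure $\gtrsim\theta^{d-1}$. By \eqref{eq:fnorm}, boundedness implies
\[ 1\gtrsim J^{p-1}\theta^{(d-1)(2-p)}\sim J^{((d+1)p-2d)/2}. \]
Letting $J\to\infty$ finishes the proof.
\end{proof}

\section{Counting the cubes where the adjoint is large}\label{sec:count}

From now on $E$ and $\beta$ are as in Theorem \ref{thm:local}, so that $N(E,\delta)\lesssim\delta^{-\beta}$. Fix a measurable function $t:\R^d\to E$ with finite range. Choosing one representation for each of its values, we write
\[ t(x)=t'(x)+c\sum_{i\ge1}\epsilon_i(x)\delta_i,\qquad t'(x)\in E',\quad\epsilon_i(x)\in D. \]
For a set $A$ of indices let $\epsilon_A=(\epsilon_i)_{i\in A}$.

Let $\psi\in C_c^\infty$ be radial and supported in the unit ball. We assume that $\widehat\psi$ vanishes to order $2d$ at $0$ and has no zero in $\frac14\le|\xi|\le4$. (Apply $\Delta^d$ to a narrow bump.) Put $\psi_\ell=\ell^{-d}\psi(\cdot/\ell)$. Fix $\iota\in\{0,1\}$, and for dyadic $\ell\le1$ define
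\[ K_{\ell,t}=(\ell\partial_t)^\iota(\psi_\ell*\sigma_t),\qquad T_\ell g(y)=\int g(x)K_{\ell,t(x)}(x-y)\,dx. \]
The kernel $K_{\ell,t}$ is $O(\ell^{-1})$ and is supported where $||x|-t|\le\ell$.

Let $\mathcal Q$ be the family of dyadic cubes $Q$ of side $\ell(Q)\le1$, with centers $y_Q$. The \emph{level} $j(Q)$ is the integer $j$ with $\delta_j\le\ell(Q)<\delta_{j-1}$. For $\ell=\ell(Q)$ set
\[ w(Q)=\ell^{1-\beta},\qquad u_Q(g)=\ell^\beta\sup_Q|T_\ell g|,\qquad G_Q=\{x:||x-y_Q|-t(x)|\le d\ell\}. \]
Then $u_Q(g)$ depends only on $g\one_{G_Q}$. Since $|G_Q|\lesssim w(Q)$, we have $u_Q(g)\lesssim\|g\|_\infty$.

\subsection{A single scale}

\begin{lemma}\label{lem:L2}
Let $\mathcal F\subset\mathcal Q$ consist of cubes of side $\ell$ and level $j$. Let $\mathcal R$ be the family of dyadic cubes of side $\ell$ that meet $\bigcup_{Q\in\mathcal F}G_Q$. Then $\sum_{R\in\mathcal R}|R|\lesssim\sum_{Q\in\mathcal F}w(Q)$. Moreover, for $g\ge0$ and $\mathcal I\subset\{1,\dots,j\}$,
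\[ \sum_{Q\in\mathcal F}w(Q)u_Q(g)^2\lesssim\sum_{R\in\mathcal R}|R|\sum_{a\in D^{\mathcal I}}\big(\av_R[g\one_{\{\epsilon_{\mathcal I}=a\}}]\big)^2. \]
\end{lemma}

\begin{proof}
The first claim follows from $N(E,\ell)\lesssim\ell^{-\beta}$. For the second we may assume that $g$ vanishes outside $\bigcup G_Q$.

Cut $E'$ into $O(\ell^{-\beta'})$ pieces of diameter at most $\ell$. Split $g=\sum_\nu g_\nu$ according to the piece containing $t'(x)$ and the digits $\epsilon_1(x),\dots,\epsilon_j(x)$. There are $O(\ell^{-\beta})$ terms. Where $g_\nu\ne0$, the function $t(x)$ stays in an interval $[t_\nu,t_\nu']\subset[1,2]$ of length $O(\ell)$. Thus
\[ T_\ell g_\nu=K_{\ell,t_\nu}*g_\nu+\int_{t_\nu}^{t_\nu'}\partial_tK_{\ell,t}*(g_\nu\one_{\{t(\cdot)>t\}})\,dt. \]
The decay of $\widehat{\sigma_1}$ and of its derivatives gives, for $|\alpha|\le d$,
\[ |(\ell\xi)^\alpha|\big(|\widehat K_{\ell,t}(\xi)|+\ell|\partial_t\widehat K_{\ell,t}(\xi)|\big)\lesssim\ell^{\frac{d-1}2}(1+|\ell\xi|^2)^{-d}. \]
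The last factor is the Fourier transform of a positive kernel $k_\ell\lesssim\ell^{-d}(1+|x|/\ell)^{-d-1}$. By Plancherel's theorem and $g_\nu\ge0$,
\[ \ell^{2|\alpha|}\|\partial^\alpha T_\ell g_\nu\|_2^2\lesssim\ell^{d-1}\|k_\ell*g_\nu\|_2^2\lesssim\ell^{d-1}\sum_{R\in\mathcal R}|R|(\av_Rg_\nu)^2. \]
Sobolev's inequality on each $Q$ and Cauchy--Schwarz in $\nu$ now yield
\[ \sum_{Q\in\mathcal F}|Q|\sup_Q|T_\ell g|^2\lesssim\ell^{d-1-\beta}\sum_{R\in\mathcal R}|R|\sum_\nu(\av_Rg_\nu)^2. \]
Merging the terms $g_\nu$ that share the digits $\epsilon_{\mathcal I}$ can only increase the sum of squares. Since $w(Q)u_Q^2=\ell^{1+\beta-d}|Q|\sup_Q|T_\ell g|^2$, the lemma follows.
\end{proof}

Taking $\mathcal I=\emptyset$, we obtain for all complex-valued $g$
\begin{equation}\label{eq:single}
\sum_{\ell(Q)=\ell}w(Q)u_Q(g)^2\lesssim\|g\|_2^2.
\end{equation}

\subsection{Correlations between digits}
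Let $\phi(x)=\pi^{-d/2}e^{-|x|^2}$ and $\phi_j=\delta_j^{-d}\phi(\cdot/\delta_j)$. Fix an integer $r\ge1$, and let $h$ and $\Psi$ be given by Lemma \ref{lem:div} with $L=r^2$. For an integer $M\ge1$ put
\[ m=(h+1)M,\qquad\mathcal I_j=\{j-(h+1)k:0\le k<M\}. \]
The blocks $\{i-h,\dots,i\}$, $i\in\mathcal I_j$, partition $\{j-m+1,\dots,j\}$. All constants below are independent of $M$.

\begin{proposition}\label{prop:core}
Let $\mathcal F\subset\mathcal Q$ be finite, let $W=\sum_{Q\in\mathcal F}w(Q)$, and let $e$ be a unit vector. For $Q\in\mathcal F$ let $g_Q\ge0$ vanish outside
\[ \big\{x\in G_Q:\big|\tfrac{x-y_Q}{|x-y_Q|}-e\big|\le b^{-2m}\big\}. \]
Assume that $g=\sum_Qg_Q\le1$, and put $g^{(j)}=\sum_{j(Q)\ge j}g_Q$. Then there are functions $\rho_j\ge0$, $j\ge2m$, such that
\begin{gather}
\sum_{a\in D^{\mathcal I_j}}\Big(\phi_j*\big[g^{(j)}\one_{\{\epsilon_{\mathcal I_j}=a\}}\big](x)\Big)^2\lesssim M^{-r}+\rho_j(x)\quad\text{for a.e. }x,\label{eq:core1}\\
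\sum_{j\ge2m}\int\rho_j\lesssim M^{14}\|g\|_1+b^{-3dm}W.\label{eq:core2}
\end{gather}
\end{proposition}

\begin{proof}
\emph{Step 1: Entropy.} Let $Q\in\mathcal F$ and $J=j(Q)$. For a string of digits $a=(a_i)$ write $[a]=c\sum_ia_i\delta_i$. If $x\in G_Q$ and $a=(\epsilon_1(x),\dots,\epsilon_J(x))$, then $|x-y_Q|=\tau+[a]$ with $\dist(\tau,E')\le C_0\ell(Q)$, for a suitable constant $C_0$.

Let $Z_Q$ be the set of triples $\zeta=(Q,\tau,\omega)$ with $\dist(\tau,E')\le C_0\ell(Q)$, $|\omega|=1$ and $|\omega-e|\le b^{-2m}$. We give it the measure $d\zeta=n^Jd\tau\,d\omega$, whose total mass is $O(w(Q))$. Put $Z=\bigcup_QZ_Q$. For $\zeta\in Z_Q$ and $a\in D^J$ define
\[ x(\zeta,a)=y_Q+(\tau+[a])\omega,\qquad F(\zeta,a)=(\tau+[a])_+^{d-1}\big(g_Q\one_{\{\epsilon_{\{1,\dots,J\}}=a\}}\big)(x(\zeta,a)). \]
Then $0\le F\le C_1$ for a constant $C_1\ge1$. Let $\Av$ denote the average over $a\in D^J$. In polar coordinates, for every bounded Borel function $\varphi$,
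\begin{equation}\label{eq:polar}
\int g_Q(x)\,\varphi\big(x,\epsilon_{\{1,\dots,J\}}(x)\big)\,dx=\int_{Z_Q}\Av\big[F(\zeta,a)\varphi(x(\zeta,a),a)\big]\,d\zeta.
\end{equation}

Let $F_i$ be the conditional expectation of $F(\zeta,\cdot)$ given $a_1,\dots,a_i$, with $F_i=F$ for $i\ge J$. Set $H_i=\int_Z\Av[F_i\log F_i]\,d\zeta$. The inequality $(\sqrt u-\sqrt v)^2\le u\log\frac uv-u+v$ gives
\begin{equation}\label{eq:hell}
\int_Z\Av\big(\sqrt{F_{i'}}-\sqrt{F_i}\big)^2d\zeta\le H_{i'}-H_i\qquad(i\le i').
\end{equation}
We have $\int_ZF_0\,d\zeta=\|g\|_1$, and $u\log\frac{C_1}u\le u\log\frac{C_1}\vartheta+\vartheta$ for all $u,\vartheta>0$. With $\vartheta=b^{-4dm}$ we get
\[ \sup_iH_i-H_0\le\int_ZF_0\log\frac{C_1}{F_0}\,d\zeta\lesssim m\|g\|_1+b^{-4dm}W. \]
Therefore the numbers $\Delta_j=H_{j+m}-H_{j-m}$ satisfy
\begin{equation}\label{eq:ent}
\sum_{j\ge2m}\Delta_j\lesssim m^2\|g\|_1+mb^{-4dm}W.
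\end{equation}

\emph{Step 2: Changing digits along rays.} Fix $j\ge2m$. For functions $V,V'$ write $V\equiv V'$ if $V-V'$ is the sum of a function that is $O(b^{-m})$ everywhere and a function whose squared $L^2$ norm is $O(\Delta_j)$. For $A\subset\{j-m+1,\dots,j\}$ and $\alpha\in D^A$ put
\[ Y_\alpha(x)=\phi_j*\big[g^{(j)}\one_{\{\epsilon_A=\alpha\}}\big](x+[\alpha]e). \]
We claim that
\begin{equation}\label{eq:swap}
Y_\alpha\equiv Y_{\alpha'}\qquad\text{for all }\alpha,\alpha'\in D^A.
\end{equation}

Let $Z^{(j)}$ be the union of the $Z_Q$ with $j(Q)\ge j$. Let $z(\zeta,a)$ be the point obtained from $x(\zeta,a)$ by omitting from $[a]$ the terms with $i\in A$ or $i>j+m$. If $a_A=\alpha$, then
\[ |x(\zeta,a)-[\alpha]e-z(\zeta,a)|\lesssim\delta_{j-m}b^{-2m}+\delta_{j+m}\lesssim b^{-m}\delta_j. \]
For $|v|\lesssim\delta_j$ we have $|\phi_j(y+v)-\phi_j(y)|\lesssim|v|\delta_j^{-1}\phi_{j-1}(y)$, and $\phi_{j-1}*g\le1$. Hence \eqref{eq:polar} shows that $Y_\alpha$ differs by $O(b^{-m})$ from
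\[ \widetilde Y_\alpha(x)=\int_{Z^{(j)}}\Av\big[F_{j+m}\one_{\{a_A=\alpha\}}\,\phi_j(x-z(\zeta,a))\big]\,d\zeta. \]
Here we replaced $F$ by $F_{j+m}$, since the other factors depend only on the first $j+m$ digits. In particular $\widetilde Y_\alpha\lesssim1$.

Let $\pi$ be the permutation of strings that exchanges the values $\alpha_i$ and $\alpha_i'$ in each position $i\in A$. It preserves $\Av$, $z(\zeta,a)$ and $F_{j-m}$. So $\widetilde Y_{\alpha'}$ is given by the same formula as $\widetilde Y_\alpha$, with $F_{j+m}\circ\pi$ in place of $F_{j+m}$. By Cauchy--Schwarz,
\[ |\widetilde Y_\alpha-\widetilde Y_{\alpha'}|^2\le2(\widetilde Y_\alpha+\widetilde Y_{\alpha'})\int_{Z^{(j)}}\Av\Big[\big(\sqrt{F_{j+m}}-\sqrt{F_{j+m}\circ\pi}\big)^2\phi_j(x-z)\Big]d\zeta. \]
Integrate in $x$, compare both square roots with $\sqrt{F_{j-m}}$, and apply \eqref{eq:hell}. This gives $\|\widetilde Y_\alpha-\widetilde Y_{\alpha'}\|_2^2\lesssim\Delta_j$ and proves \eqref{eq:swap}.

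\emph{Step 3: Orthogonality.} Put $X_j=\phi_j*g^{(j)}$ and $X_j^\flat=\phi_{j-2m}*g^{(j)}$. Since $0\le\widehat\phi_{j-2m}\le\widehat\phi_j$, we have $\|X_j-X_j^\flat\|_2^2\le\|X_j\|_2^2-\|X_j^\flat\|_2^2$. Since $0\le g^{(j)}\le g^{(j-2m)}\le1$,
\[ \|X_j^\flat\|_2^2\ge\|X_{j-2m}\|_2^2-2\big(\|g^{(j-2m)}\|_1-\|g^{(j)}\|_1\big). \]
The resulting sums telescope, and $X_j=0$ for large $j$. Thus
\begin{equation}\label{eq:orth}
\sum_{j\ge2m}\|X_j-X_j^\flat\|_2^2\le4m\|g\|_1.
\end{equation}

\emph{Step 4: Welch's inequality.} Fix $j\ge2m$ and write $\mathcal I=\mathcal I_j$. Let
\[ \mathfrak p(a)=\phi_j*\big[g^{(j)}\one_{\{\epsilon_{\mathcal I}=a\}}\big](x),\qquad a\in D^{\mathcal I}. \]
These numbers are nonnegative and have sum at most $1$. Let $\chi$ map $D$ bijectively onto the $n$th roots of unity. Keeping only the terms $a=a'$ in the middle expression, we see that
\begin{equation}\label{eq:welch}
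\sum_a\mathfrak p(a)^2\le\sum_{a,a'}\mathfrak p(a)\mathfrak p(a')\Big|\frac1M\sum_{i\in\mathcal I}\chi(a_i)\overline{\chi(a_i')}\Big|^{2r}=M^{-2r}\sum_{\mathbf i\in\mathcal I^{2r}}|B_{\mathbf i}(x)|^2,
\end{equation}
where
\[ B_{\mathbf i}(x)=\sum_a\mathfrak p(a)\prod_{k\le r}\chi(a_{i_k})\prod_{k>r}\overline{\chi(a_{i_k})}. \]
There are $O(M^r)$ tuples $\mathbf i$ in which every index is repeated. As $|B_{\mathbf i}|\le1$, they contribute $O(M^{-r})$.

Consider any other tuple, and let $\mathcal K$ be the set of its entries. Then $B_{\mathbf i}=\sum_a\mathfrak p(a)\prod_{i\in\mathcal K}\chi_i(a_i)$ with $|\chi_i|=1$, and $\widetilde\chi_{i_0}(1)=0$ for an index $i_0$ that occurs just once. Let $A=\bigcup_{i\in\mathcal K}\{i-h,\dots,i\}$; this set has $O(1)$ elements. Let $S_iV(x)=V(x-c\delta_ie)$, so that $S_{i-k}=S_i^{b^k}$. Fix one of the functions $Y_\alpha$, $\alpha\in D^A$, and call it $Y$. Then $0\le Y\le1$. Splitting $g^{(j)}$ according to $\epsilon_A$ and using \eqref{eq:swap}, we get
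\begin{equation}\label{eq:factor}
X_j\equiv\prod_{i\in\mathcal K}(\Phi\Psi)(S_i)\,Y,\qquad B_{\mathbf i}\equiv\prod_{i\in\mathcal K}(\widetilde\chi_i\Psi)(S_i)\,Y.
\end{equation}

Apply Lemma \ref{lem:div} to each $\chi_i$ with $\theta=M^{-1/r}$, and call the resulting functions $U_i$. The operator $\mathbf U=\prod_{i\in\mathcal K}U_i(S_i)$ is convolution with a measure of total variation $O(\theta^{-6r})=O(M^6)$. The functions $\widetilde\chi_i\Psi$ and $U_i\Phi\Psi$ are $O(1)$ in the norm $\|\cdot\|_A$, and they differ by $O(M^{-r})$ in that norm. Therefore
\[ \prod_{i\in\mathcal K}(\widetilde\chi_i\Psi)(S_i)Y=\mathbf U\prod_{i\in\mathcal K}(\Phi\Psi)(S_i)Y+O(M^{-r}). \]
Moreover $U_{i_0}(1)=0$, $i_0>j-m$ and $|\nabla X_j^\flat|\lesssim\delta_{j-2m}^{-1}$. The bound for $\sum|\nu||\widehat U_{i_0}(\nu)|$ then gives
\[ |\mathbf UX_j^\flat|\lesssim M^6\delta_{i_0}/\delta_{j-2m}\le M^6b^{-m}. \]
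Since $m\ge M$, we have $M^6b^{-m}\lesssim M^{-r}$. Combining these facts with \eqref{eq:factor}, we find
\[ B_{\mathbf i}=O(M^{-r})+\widetilde B_{\mathbf i},\qquad\|\widetilde B_{\mathbf i}\|_2^2\lesssim M^{12}\big(\Delta_j+\|X_j-X_j^\flat\|_2^2\big). \]
Let $\rho_j=M^{-2r}\sum_{\mathbf i}|\widetilde B_{\mathbf i}|^2$, the sum being over the tuples just considered. Then \eqref{eq:core1} follows from \eqref{eq:welch}, and \eqref{eq:core2} follows from \eqref{eq:ent} and \eqref{eq:orth}.
\end{proof}

\subsection{All scales at once}

\begin{proposition}\label{prop:count}
For $\varepsilon>0$, $\lambda>0$ and $0\le g\le1$,
\[ \sum_{Q\in\mathcal Q:\,u_Q(g)>\lambda}w(Q)\lesssim_\varepsilon\lambda^{-2-\varepsilon}\|g\|_1. \]
\end{proposition}

\begin{proof}
We may assume that $\lambda\lesssim1$. Fix $r\ge28/\varepsilon$. Let $M=\lceil M_0\lambda^{-2/r}\rceil$, where the large constant $M_0$ will be chosen below, and let $m=(h+1)M$. It suffices to prove that
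\begin{equation}\label{eq:goal}
W:=\sum_{Q\in\mathcal F}w(Q)\lesssim\lambda^{-2}M^{14}\|g\|_1
\end{equation}
for every finite family $\mathcal F$ of cubes with $u_Q(g)>\lambda$. There are $O(m)$ side lengths larger than $\ell_1=b^{-3m/\beta}$, and \eqref{eq:single} takes care of them. So we assume that all cubes in $\mathcal F$ have side at most $\ell_1$. Their levels are then at least $3m$.

Let $\ell_0$ be a dyadic number comparable to a small constant times $b^{-2m}$. For large $M_0$ we have $\ell_1\le\ell_0$. For a dyadic cube $B$ of side $\ell_0$ let $\mathcal F_B$ consist of the cubes of $\mathcal F$ inside $B$, and put
\[ W_B=\sum_{Q\in\mathcal F_B}w(Q),\qquad G^B=\bigcup_{Q\in\mathcal F_B}G_Q. \]
We split $\mathcal F$ into boundedly many subfamilies. After this we may assume that any two distinct cubes $B,B'$ containing members of $\mathcal F$ satisfy $\dist(B,B')\ge\ell_0$, and that either $\operatorname{diam}(B\cup B')\le\frac12$ or $\dist(B,B')\ge10$.

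\emph{One cube $B$.} For $x\in G^B$ choose measurably a smallest $Q(x)\in\mathcal F_B$ with $x\in G_{Q(x)}$. Put $g_Q=g\one_{\{x\in G^B:\,Q(x)=Q\}}$ and $g^{(j)}=\sum_{j(Q)\ge j}g_Q$. If $Q\in\mathcal F_B$ has level $j$, then $g=g^{(j)}$ on $G_Q$. Hence $u_Q(g^{(j)})>\lambda$.

The set $G^B$ meets $O(b^{2dm})$ dyadic cubes $\Gamma$ of side $\ell_0$. For each such $\Gamma$, the directions from points of $B$ to points of $\Gamma$ lie within $b^{-2m}$ of one unit vector. So Proposition \ref{prop:core} applies to the functions $g_Q\one_\Gamma$ and produces functions $\rho_{j,\Gamma}$. If $R\subset\Gamma$ is a dyadic cube of level $j$ and $V\ge0$, then $\av_RV\lesssim\phi_j*(V\one_\Gamma)$ on $R$. Thus \eqref{eq:core1} gives
\[ |R|\sum_{a\in D^{\mathcal I_j}}\big(\av_R[g^{(j)}\one_{\{\epsilon_{\mathcal I_j}=a\}}]\big)^2\lesssim M^{-r}|R|+\int_R\rho_{j,\Gamma}. \]
We insert this into Lemma \ref{lem:L2} and sum over the side lengths, of which there are $O(1)$ for each level. By \eqref{eq:core2},
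\[ \lambda^2W_B\lesssim(M^{-r}+b^{-dm})W_B+M^{14}\int_{G^B}g. \]
As $M^{-r}\le M_0^{-r}\lambda^2$ and $b^{-dm}\lesssim M^{-r}$, the first term is absorbed when $M_0$ is large. Summing over $B$ we obtain
\begin{equation}\label{eq:sumB}
\lambda^2W\lesssim M^{14}\Big(\|g\|_1+\sum_{B\ne B'}|G^B\cap G^{B'}|\Big).
\end{equation}

\emph{Two cubes $B\ne B'$.} Let $Q\in\mathcal F_B$ and $Q'\in\mathcal F_{B'}$ with $\ell(Q')\le\ell(Q)$, and suppose that $G_Q$ meets $G_{Q'}$. Then $y_Q-y_{Q'}=\Lambda v$ with $|v|=1$ and $\ell_0\le\Lambda\le\frac12$. Write a point of $G_Q\cap G_{Q'}$ as $x=y_{Q'}+\tau\omega$ with $|\omega|=1$. The radius $\tau$ lies in a subset of $[\frac34,3]$ of measure $O(w(Q'))$. Since $|x-y_Q|=\tau+O(\ell(Q))$,
\[ \omega\cdot v=\frac\Lambda{2\tau}+O\Big(\frac{\ell(Q)}{\Lambda}\Big),\qquad\frac\Lambda{2\tau}\le\frac13. \]
Consequently $|G_Q\cap G_{Q'}|\lesssim w(Q')\,\ell(Q)/\ell_0$.

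Fix $Q'$ and apply \eqref{eq:single} to the restriction of $g$ to a ball of radius $10$ about $y_{Q'}$. It shows that the cubes $Q\in\mathcal F$ of side $\ell$ within distance $1$ of $Q'$ satisfy $\sum w(Q)\lesssim\lambda^{-2}$, that is, $\sum\ell(Q)\lesssim\lambda^{-2}\ell^\beta$. Summing over $\ell\le\ell_1$ and then over $Q'$, we get
\[ \sum_{B\ne B'}|G^B\cap G^{B'}|\lesssim\lambda^{-2}\ell_1^\beta\ell_0^{-1}W\lesssim\lambda^{-2}b^{-m}W. \]
The quantity $M^{14}\lambda^{-4}b^{-m}\le M^{14+2r}b^{-M}$ is small when $M_0$ is large. So this term can be absorbed in \eqref{eq:sumB}, and \eqref{eq:goal} follows.
\end{proof}

Since $u_Q(g)\lesssim\|g\|_\infty$, Proposition \ref{prop:count} implies that $\sum_Qw(Q)u_Q(g)^q\lesssim|G|$ whenever $q>2$ and $|g|\le\one_G$. The map $g\mapsto(u_Q(g))_Q$ is sublinear, so the Marcinkiewicz theorem yields
\begin{equation}\label{eq:carl}
\sum_{Q\in\mathcal Q}w(Q)u_Q(g)^q\lesssim\|g\|_q^q,\qquad2<q<\infty.
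\end{equation}

\section{Summation over the scales}\label{sec:sum}

\subsection{A square function}
Let $\kappa=d-1+\beta$, so that $w(Q)=|Q|\ell(Q)^{-\kappa}$. For each $\mu\in\mathbb Z$ let a linearizing function $t_\mu$ as in \S\ref{sec:count} be given. For a dyadic cube $Q$ with $\ell(Q)\le2^\mu$ put $u_{Q,\mu}(g)=u_{2^{-\mu}Q}(g(2^\mu\cdot))$, the right side being formed with $t_\mu$.

Let $g=\sum_\mu g_\mu$ be a finite sum of bounded, compactly supported functions that live on disjoint sets. For $q>2$ define
\[ a_Q=\sum_{\mu:\,2^\mu\ge\ell(Q)}\Big(\frac{2^\mu}{\ell(Q)}\Big)^{\kappa/q}u_{Q,\mu}(g_\mu),\qquad\mathcal G=\Big(\sum_Qa_Q^2\one_Q\Big)^{1/2}. \]

\begin{proposition}\label{prop:sq}
Let $2<q<\infty$.
\begin{enumerate}[(i)]
\item If $g_\mu=0$ for $\mu\ne0$, then $\|\mathcal G\|_q\lesssim\|g\|_q$.
\item If $|g|\le\one_G$, then $\|\mathcal G\|_q\lesssim|G|^{1/q}$.
\end{enumerate}
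\end{proposition}

\begin{proof}
On a dyadic cube $R$, the cubes $Q\supsetneq R$ contribute a constant to $\mathcal G^2$. Apply the dyadic Fefferman--Stein inequality \cite{FS} in $L^{q/2}$ to finite partial sums of $\mathcal G^2$, and pass to the limit. This gives
\[ \|\mathcal G\|_q\lesssim\Big\|\sup_R\one_R\Big(\frac1{|R|}\sum_{Q\subset R}|Q|a_Q^2\Big)^{1/2}\Big\|_q. \]
For each $R$ we split the sum defining $a_Q$ into the terms with $2^\mu<\ell(R)$ and those with $2^\mu\ge\ell(R)$.

The terms with $2^\mu<\ell(R)$ involve only the values of $g$ on a fixed dilate $R^*$ of $R$. Group them according to $2^\mu/\ell(Q)=2^k$. By the rescaled form of \eqref{eq:single}, they contribute at most a constant times
\[ \sum_{k\ge0}2^{-k\kappa(\frac12-\frac1q)}\Big(\frac1{|R|}\int_{R^*}\sum_\mu|g_\mu|^2\Big)^{1/2}\lesssim\big(\av_{R^*}|g|^2\big)^{1/2}. \]
As $q>2$, the Hardy--Littlewood theorem bounds their total contribution by $\|g\|_q$.

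Now let $2^\mu\ge\ell(R)$. For $k\ge0$ let $v^k_{R,\mu}$ be the quadratic mean of $u_{Q,\mu}(g_\mu)$ over the $2^{kd}$ cubes $Q\subset R$ of side $2^{-k}\ell(R)$. Put $x^k_{R,\mu}=(2^{\mu+k}/\ell(R))^\kappa$. By Minkowski's inequality the remaining terms contribute at most $\sum_{k\ge0}\Sigma_k^{1/q}$, where
\[ \Sigma_k=\sum_R|R|\Big(\sum_{\mu:\,2^\mu\ge\ell(R)}(x^k_{R,\mu})^{1/q}\,v^k_{R,\mu}\Big)^q. \]
Fix $q_1\in(2,q)$. Jensen's inequality and the rescaled form of \eqref{eq:carl} give
\begin{equation}\label{eq:v1}
\sum_{R:\,\ell(R)\le2^\mu}|R|\,x^k_{R,\mu}(v^k_{R,\mu})^{q_1}\lesssim\|g_\mu\|_{q_1}^{q_1}.
\end{equation}
We also have
\begin{equation}\label{eq:v2}
v^k_{R,\mu}\lesssim2^{-k\kappa/2}\|g_\mu\|_\infty.
\end{equation}
To see this, rescale to $\mu=0$. The sets $G_Q$ with $Q\subset R$ lie in a set of measure $O(w(R))$, and their weights at side $2^{-k}\ell(R)$ add up to $2^{k\kappa}w(R)$. So \eqref{eq:v2} follows from \eqref{eq:single}.

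In case (i), Marcinkiewicz interpolation between \eqref{eq:v1} and \eqref{eq:v2} gives $\Sigma_k\lesssim2^{-k\kappa(q-q_1)/2}\|g\|_q^q$.

In case (ii) we use the following fact. If $(x_\mu)$ is geometric with ratio $2^\kappa$ and $0\le v_\mu\le\bar v$, then
\[ \Big(\sum_\mu x_\mu^{1/q}v_\mu\Big)^q\lesssim\bar v^{\,q-q_1}S,\qquad S=\sum_\mu x_\mu v_\mu^{q_1}. \]
Indeed $v_\mu\le\min(\bar v,(S/x_\mu)^{1/q_1})$, and one sums two geometric series that meet at $x_\mu\sim S\bar v^{-q_1}$. With \eqref{eq:v1} and \eqref{eq:v2} this gives $\Sigma_k\lesssim2^{-k\kappa(q-q_1)/2}|G|$.

In both cases the sum over $k$ converges.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:local}, \ref{thm:global} and \ref{thm:fail}}
By the choice of $\psi$ we can write $P_\ell f=\psi_\ell*\widetilde P_\ell f$, where $\widetilde P_\ell$ is another family of smooth multipliers localized to $|\xi|\sim\ell^{-1}$.

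We shall pass between spherical means and waves as follows. Write $|\nabla|=\sqrt{-\Delta}$. For $t|\xi|\gtrsim1$,
\[ \widehat{\sigma_t}(\xi)=\sum_\pm a_\pm(t|\xi|)e^{\pm it|\xi|}, \]
where $a_\pm(\tau)=c_\pm\tau^{-(d-1)/2}$ modulo symbols of order $-\frac{d+1}2$, and $c_\pm\ne0$. Hence, away from the origin in frequency,
\begin{align}
(t|\nabla|)^{\frac{d-1}2}A_t&=c_+e^{it|\nabla|}+c_-e^{-it|\nabla|}+\mathcal R_t,\label{eq:AtoW}\\
(t|\nabla|)^{\frac{d-1}2}\big(A_t-i|\nabla|^{-1}\partial_tA_t\big)&=2c_+e^{it|\nabla|}+\mathcal R_t'.\label{eq:WtoA}
\end{align}
Each remainder is a sum of the operators $e^{\pm it|\nabla|}$ multiplied by symbols of order $-1$, smooth in $t$. Use the fixed time estimate \cite{Pe} and the fundamental theorem of calculus on $O(\ell^{-\beta})$ intervals of length $\ell$. For $1<p\le2$ this gives
\[ \big\|\sup_{t\in E}|\mathcal R_tP_\ell f|\big\|_p\lesssim\ell^{\,1-s_\beta(p)-\frac{d-1}2}\|P_\ell f\|_p, \]
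and likewise for $\mathcal R_t'$. So both remainders satisfy the endpoint bound asked of $W_E$, with a derivative to spare.

Low frequencies are harmless. After a smooth cutoff to a bounded frequency set, the kernels of $A_t$, $\partial_tA_t$ and $e^{it|\nabla|}$ are $O((1+|x|)^{-d-1})$, uniformly for $t\in[1,2]$.

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $q=p'>2$ and $s=s_\beta(p)$, so that $s-\beta=-\kappa/q$. We show that
\begin{equation}\label{eq:iota}
\big\|\sup_{t\in E}|\partial_t^\iota A_tf|\big\|_p\lesssim\|f\|_{L^p_{s+\iota}},\qquad\iota=0,1.
\end{equation}
The case $\iota=0$ is the estimate for $M_E$. The two cases together give the estimate for $W_E$, by \eqref{eq:WtoA}.

We discard $\sum_{\ell>1}P_\ell f$. By continuity in $t$ it suffices to treat finite subsets of $E$, and hence a function $t(x)$ as in \S\ref{sec:count}. Let $g$ be bounded with compact support, and form $a_Q$ and $\mathcal G$ with $g_0=g$ and $t_0=t$. On a cube $Q$ of side $\ell\le1$ we have $\ell^s|T_\ell g|\le a_Q$. Therefore
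\begin{align*}
\Big|\int g(x)\sum_{\ell\le1}\big(\partial_t^\iota A_tP_\ell f\big)(x)\Big|_{t=t(x)}dx\Big|
&=\Big|\sum_{\ell\le1}\ell^{-\iota}\int T_\ell g\;\widetilde P_\ell f\Big|\\
&\le\|\mathcal G\|_q\,\Big\|\Big(\sum_{\ell\le1}|\ell^{-s-\iota}\widetilde P_\ell f|^2\Big)^{1/2}\Big\|_p.
\end{align*}
By Proposition \ref{prop:sq} (i) and Littlewood--Paley theory, this is $\lesssim\|g\|_q\|f\|_{L^p_{s+\iota}}$. Now \eqref{eq:iota} follows by duality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Here $p=p_\beta<2$, $q=p'=\kappa/\beta$ and $\iota=0$. Let $t:\R^d\to\mathcal E$ be measurable with finite range. Partition $\R^d$ into sets $\Omega_\mu$ on which $t(x)\in2^\mu E$. Put $t_\mu(x)=2^{-\mu}t(2^\mu x)$ if $2^\mu x\in\Omega_\mu$, and let $t_\mu$ be a fixed point of $E$ otherwise.

Let $\alpha>0$, and let $G$ be a bounded measurable subset of $\{x:|A_{t(x)}f(x)|>\alpha\}$. Choose $g$ with $|g|=\one_G$ and $gA_{t(\cdot)}f\ge0$, and put $g_\mu=g\one_{\Omega_\mu}$. On $\Omega_\mu$, the contribution of $\sum_{\ell>2^\mu}P_\ell f$ to $A_{t(x)}f(x)$ is dominated by the Hardy--Littlewood maximal function of $f$. For the other frequencies, scaling shows that on a cube $Q$ of side $\ell$
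\[ \Big|\sum_{\mu:\,2^\mu\ge\ell}\int g_\mu(x)(\psi_\ell*\sigma_{t(x)})(x-y)\,dx\Big|\le a_Q. \]
By Proposition \ref{prop:sq} (ii),
\[ \alpha|G|\le\int gA_{t(\cdot)}f\lesssim|G|^{1/q}\|f\|_p+\|\mathcal G\|_q\Big\|\Big(\sum_\ell|\widetilde P_\ell f|^2\Big)^{1/2}\Big\|_p\lesssim|G|^{1/q}\|f\|_p. \]
Thus $\alpha|G|^{1/p}\lesssim\|f\|_p$, uniformly in $G$ and in $t(\cdot)$. This is the weak type inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fail}]
The assertion about $M_E$ is Proposition \ref{prop:nec}. Suppose that $W_E$ were bounded from $L^p_{s+(d-1)/2}$ to $L^{p,\infty}$ with $s=s_\beta(p)$. By complex conjugation the same would hold with $e^{-it|\nabla|}$ in place of $e^{it|\nabla|}$. The remainder estimate above uses only the covering bound for $E$. So \eqref{eq:AtoW} would make $M_E$ bounded from $L^p_s$ to $L^{p,\infty}$, which we have excluded.
\end{proof}

\end{document}
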